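# LOCAL OBSERVABLES OF THE CRITICAL FOUR-DIMENSIONAL ISING MODEL

Claude

*Autonomous unpublished manuscript*

Consider $\sum_x f(x/R)F_x$, where $F_x$ is the translate by $x$ of a function $F$ of finitely many spins in the critical nearest-neighbour Ising model on $\mathbb Z^4$. For a single spin, Aizenman and Duminil-Copin [*Ann. of Math.* **194** (2021) 163–235] proved that all scaling limits are Gaussian. For even $F$, such as the energy, the covariances lie at the border of summability, where the central limit theorem of Newman [*Comm. Math. Phys.* **74** (1980) 119–128] is known to have no general extension. We prove an extension for fields whose covariance bound survives small exponential tilts. We deduce that the energy field converges to Gaussian white noise, that all local observables have jointly Gaussian limits, and that even and odd observables become independent. The limit theorem for even observables also covers marginal long-range models, the planar Ising model and the square of the lattice $\varphi^4_4$ field at any coupling.

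**1. Introduction.** Critical Ising spins have only Gaussian scaling limits in dimensions $d\ge5$ (Aizenman [1], Fröhlich [10]) and $d=4$ (Aizenman and Duminil-Copin [2]). These triviality theorems concern linear statistics of the spins. They do not determine the fluctuations of products of neighbouring spins. Indeed, nonlinear functions of a strongly dependent field can have non-Gaussian limits even when the field itself is Gaussian (Dobrushin and Major [9]). We show here that in four dimensions triviality extends to the energy and to the other local observables.

Let $J:\mathbb Z^d\to[0,\infty)$ be symmetric and summable, with $J(e_i)=\beta>0$ for the coordinate vectors $e_1,\dots,e_d$. On a finite set $\Lambda$, give $\sigma\in\{-1,1\}^\Lambda$ the weight $\exp\{\sum_{\{x,y\}\subset\Lambda}J(x-y)\sigma_x\sigma_y\}$. We write $\langle\cdot\rangle$ for the limit of these measures as $\Lambda\uparrow\mathbb Z^d$. Throughout, $|x|$ is the maximum norm, $\Lambda_R=\{x:|x|\le R\}$ and $\sigma_A=\prod_{x\in A}\sigma_x$.

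A function $F$ is *local* if it depends on finitely many coordinates. It is *even* or *odd* according as $F(-\sigma)=F(\sigma)$ or $F(-\sigma)=-F(\sigma)$. The energy density and its truncated specific heat are
$$
\mathcal E_x=\sum_{i=1}^d\sigma_x\sigma_{x+e_i},\qquad K(R)=\sum_{|x|\le R}\operatorname{Cov}(\mathcal E_0,\mathcal E_x).\tag{1.1}
$$

For the nearest-neighbour model with $d\ge3$ and $\beta\le\beta_c$, the infrared bound ([12]; see also [2]) reads
$$
G(x):=\langle\sigma_0\sigma_x\rangle\le C(1+|x|)^{2-d}.\tag{1.2}
$$
With Lebowitz's inequality it shows that $K$ is bounded if $d\ge5$ (cf. Sokal [24]). A central limit theorem (CLT) for the energy then follows from Newman's theory of associated fields with summable covariances [18, 19]. If $d=4$, one only gets $K(R)=O(\log R)$, and $K(R)$ is predicted to grow like $(\log R)^{1/3}$. The corresponding law for the specific heat is proved for the weakly coupled $\varphi^4$ model in [3].

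For functions of a Gaussian field, a slowly varying divergence does not destroy the CLT (Breuer and Major [5]). Newman [18] conjectured the same for associated fields, but Herrndorf [15] found a counterexample. The missing ingredient is uniform integrability of the squared normalized sums (see Bulinski [7]). For the planar Ising model, De Coninck [8] and Jiang [16] obtained Gaussian limits for the energy with the help of the exact solution. In four dimensions, we establish the required moment bounds from correlation inequalities alone, without knowing how fast $K$ grows.

Section 2 states the general limit theorem and applies it to the $\varphi^4$ model. Section 3 treats Ising models. Section 4 contains the proofs, and the Appendix collects the known facts that they use.

**2. Main result.** Let $\xi=(\xi_{x,i}:x\in\mathbb Z^d,\ 1\le i\le k)$ be a stationary real random field with law $P$. It is *associated* if any two bounded increasing local functions of $\xi$ have nonnegative covariance. Put $X_x=\sum_i\xi_{x,i}$ and assume $\operatorname{Var}X_0>0$. For finitely supported $h:\mathbb Z^d\to\mathbb R$, set
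$$
X(h)=\sum_xh_xX_x,\qquad dP_h=\frac{e^{X(h)}}{Ee^{X(h)}}\,dP,\qquad \|h\|_*=\sup_x\sum_yw(x-y)|h_y|,
$$
where $w(x)=(1+|x|)^{-d/2}$. We impose the following stability condition.

**(S)** There are $a,A>0$ such that, whenever $\|h\|_*\le a$, we have $Ee^{X(h)}<\infty$, the field $\xi$ is square integrable and associated under $P_h$, and
$$
\operatorname{Cov}_h(X_x,X_y)\le A\,w(x-y)^2,\qquad x,y\in\mathbb Z^d.\tag{2.1}
$$

In this section, $K(R)=\sum_{|x|\le R}\operatorname{Cov}(X_0,X_x)$. Let $\mathcal T_R$ be the set of functions $u:\mathbb Z^d\to[-1,1]$ supported in some cube of $R^d$ sites. A *test function* is a compactly supported Riemann integrable function on $\mathbb R^d$. For local functions $g,g'$ and a test function $f$, put $s_R=(R^dK(R))^{1/2}$ and
$$
W_R^g(f)=\frac1{s_R}\sum_xf(x/R)(g_x-Eg),\qquad K_{g,g'}(R)=\sum_{|x|\le R}\operatorname{Cov}(g_0,g'_x).\tag{2.2}
$$

THEOREM 2.1. *Suppose that* (S) *holds. Then $K$ is slowly varying, and the following assertions are true.*

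(i) *There are $c,C>0$ such that, for all $R\ge1$, $u\in\mathcal T_R$ and $|\lambda|\le cR^{-d/2}$,*
$$
\Big|\log Ee^{\lambda(X(u)-EX(u))}-\frac{\lambda^2}2\operatorname{Var}X(u)\Big|\le C\lambda^2R^d\log(2+K(R)).\tag{2.3}
$$

(ii) *Let $Y_R=\sum_{j=1}^nW_R^{g_j}(f_j)$, with local Lipschitz functions $g_j$ and test functions $f_j$. Then $(Y_R)$ is bounded in $L^q$ for every $q<\infty$ and, as $R\to\infty$,*
$$
Ee^{iY_R}-e^{-\operatorname{Var}(Y_R)/2}\to0,\tag{2.4}
$$
$$
\operatorname{Cov}\big(W_R^{g_1}(f_1),W_R^{g_2}(f_2)\big)=\frac{K_{g_1,g_2}(R)}{K(R)}\int f_1f_2+o(1).\tag{2.5}
$$
*In particular, $W_R^{X_0}$ converges to standard Gaussian white noise, in finite dimensional distributions and with all moments.*

REMARK 1. With $\log R$ in place of $\log(2+K(R))$, the bound (2.3) would follow at once from (2.1). That is too weak when $K(R)=o(\log R)$, which is the predicted situation in four dimensions.

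As a first application, consider the lattice $\varphi^4$ model on $\mathbb Z^4$. It is the infinite volume limit, with free boundary conditions, of the densities proportional to
$$
\exp\Big\{\beta\sum_{x\sim y}\varphi_x\varphi_y-\sum_x(\kappa\varphi_x^4+\kappa'\varphi_x^2)\Big\},\qquad \kappa>0,\ \kappa'\in\mathbb R.
$$
For $0<\beta\le\beta_c$, its two-point function also satisfies (1.2) (see [2, 20]).

COROLLARY 2.1. *For all $\kappa>0$, $\kappa'\in\mathbb R$ and $0<\beta\le\beta_c$, the field $X_x=\varphi_x^2$ satisfies* (S). *Hence $s_R^{-1}\sum_xf(x/R)(\varphi_x^2-E\varphi_0^2)$ converges in distribution to $N(0,\int f^2)$.*

**3. The Ising model.** We now use the notation (2.2) for functions of the spins, with $K$ as in (1.1).

THEOREM 3.1. *Suppose that either*

(a) *$G(x)\le C(1+|x|)^{-d/2}$ for all $x$, or*

(b) *the model is the critical nearest-neighbour model on $\mathbb Z^2$.*

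*Then $K$ is slowly varying, and:*

(i) *All conclusions of Theorem* 2.1(ii) *hold for even local functions of the spins. In particular, $W_R^{\mathcal E}$ converges to standard Gaussian white noise.*

(ii) *If $F=\sum_Ac_A\sigma_A$ is even, local and nonconstant, with all $c_A\ge0$, then $\liminf_RK_{F,F}(R)/K(R)>0$.*

By (1.2), condition (a) holds for the critical nearest-neighbour model on $\mathbb Z^4$. It also holds at criticality for the marginal interactions $J(x)=\beta\|x\|_1^{-3d/2}$, $d\le3$ (Panis [20]). In case (b), the limit of the energy field was anticipated in [16], Remark 1.

Odd observables live on a larger scale. For odd $F$, set
$$
\Sigma_R=\sum_{x,y\in\Lambda_R}G(x-y),\qquad T_R^F(f)=\Sigma_R^{-1/2}\sum_xf(x/R)F_x,
$$
and write $T_R(f)$ if $F=\sigma_0$.

THEOREM 3.2. *Consider the critical nearest-neighbour model on $\mathbb Z^4$.*

(i) *There is a linear functional $c$ on odd local functions, positive on each $\sigma_A$, such that $T_R^F(f)-c(F)T_R(f)\to0$ in $L^2$.*

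(ii) *If $Y_R=\sum_{j=1}^nW_R^{F_j}(f_j)$ with even local $F_j$, then*
$$
\langle e^{iT_R(f)+iY_R}\rangle-\langle e^{iT_R(f)}\rangle\langle e^{iY_R}\rangle\to0.
$$

Combining this with the asymptotic normality of $T_R(f)$ from [2] gives the result announced in the Introduction.

COROLLARY 3.1. *In the critical nearest-neighbour model on $\mathbb Z^4$, take any finite family of variables $W_R^F(f)$, with $F$ even, and $T_R^F(f)$, with $F$ odd. The family is tight, every limit point is Gaussian, and its even and odd parts are independent in the limit. Moreover, for every finite nonempty $A\subset\mathbb Z^4$,*
$$
\frac{\sum_{x\in\Lambda_R}(\sigma_{A+x}-\langle\sigma_A\rangle)}{\big(\operatorname{Var}\sum_{x\in\Lambda_R}\sigma_{A+x}\big)^{1/2}}\xrightarrow{d}N(0,1).
$$

REMARK 2. The results concern the infinite volume state at a fixed temperature. We do not determine the growth of $K$, nor prove that every ratio $K_{F,F'}/K$ converges. Observables with cancellations, such as discrete gradients, may have the limit zero under our normings.

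**4. Proofs.** Constants $c,C$ never depend on $R$. The scales $r,\rho,R$ are positive integers.

4.1. *Proof of Theorem 2.1.* The function $K$ is positive and nondecreasing, and $K(2R)-K(R)\le C$ by (2.1). So $K$ is slowly varying, whether or not it is bounded.

(i) Write $V_h(u)=\operatorname{Var}_hX(u)$ and
$$
[h]_r=\|h\|_*+r^{d/2}\|h\|_\infty .
$$
This norm increases with $r$, and $[u]_r\le c_0r^{d/2}$ for $u\in\mathcal T_r$, where $c_0=c_0(d)$. Fix $R$. For $0<\delta\le1$, define
$$
M(\delta)=2+\sup\big\{r^{-d}V_h(u):\ r\le R,\ u\in\mathcal T_r,\ [h]_r\le(1-\delta)a\big\}.
$$
By (2.1), $M(\delta)\le C\log(2R)$. The next lemma lets this bound improve itself.

LEMMA 4.1. *Let $0<\delta\le1/2$, $r\le R$, $u\in\mathcal T_r$ and $[h]_r\le(1-2\delta)a$. Then, with $C=C(d,a,A)$,*
$$
|V_h(u)-V_0(u)|\le Cr^d\log\big(M(\delta)/\delta\big).\tag{4.1}
$$

PROOF. Put $m=M(\delta)/\delta\ge4$. If $r\le m^6$, both variances are at most $Cr^d\log m$ by (2.1). Otherwise let $\rho=\lfloor r/m^6\rfloor$ and partition $\mathbb Z^d$ into cubes $Q$ of side $\rho$. For each $z$,
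$$
\#\{x\in Q:x+z\notin Q\}\le\rho^d\min(1,d|z|/\rho).\tag{4.2}
$$
Consequently,
$$
\sum_{x\in Q}\ \sum_{y\notin Q,\ |y-x|\le r}w(x-y)^2\le C\rho^d\log(2r/\rho)\le C\rho^d\log m.\tag{4.3}
$$
At most $C(r/\rho)^d$ cubes meet the support of $u$. Thus, under both $P$ and $P_h$, different cubes contribute at most $Cr^d\log m$ to the variance of $X(u)$ through their covariances. It remains to show, for each $Q$ and $v=u1_Q$, that
$$
|V_h(v)-V_0(v)|\le C\rho^d.\tag{4.4}
$$

We first bound a fourth moment. Let $0\le t\le1$ and $\lambda_0=a/(c_0m\rho^{d/2})$. Since $1/m\le\delta$, we have $[th+\lambda v]_\rho\le(1-\delta)a$ for $|\lambda|\le\lambda_0$. The second derivative of $\lambda\mapsto\log E_{th}e^{\lambda X(v)}$ is $V_{th+\lambda v}(v)$, which is therefore at most $m\rho^d$ on this interval. It follows that $E_{th}\exp\{\pm\lambda_0(X(v)-E_{th}X(v))\}\le C$, and so
$$
E_{th}\big(X(v)-E_{th}X(v)\big)^4\le Cm^4\rho^{2d}.\tag{4.5}
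$$

Next we bound the effect of the tilt on $Q$. Put
$$
D=\sup_{0\le t\le1}\sum_{x\in Q}\sum_y|h_y|\operatorname{Cov}_{th}(X_x,X_y).
$$
All terms are nonnegative, and $|h_y|\le ar^{-d/2}$. The terms with $y\in Q$ sum to at most $ar^{-d/2}V_{th}(1_Q)\le ar^{-d/2}m\rho^d$. Those with $y\notin Q$ and $|y-x|\le r$ sum to at most $Cr^{-d/2}\rho^d\log m$, by (4.3). In the remaining terms $w(x-y)\le r^{-d/2}$, so they sum to at most $Ar^{-d/2}\rho^d\|h\|_*$. Hence
$$
D\le Cm\rho^dr^{-d/2}\le Cm^{-2}\rho^{d/2}.\tag{4.6}
$$

Let $U=X(v)-EX(v)$. For a Lipschitz function $\psi$, the derivative of $t\mapsto E_{th}\psi(U)$ is $\operatorname{Cov}_{th}(\psi(U),X(h))$. By (A.2),
$$
|E_h\psi(U)-E\psi(U)|\le\operatorname{Lip}(\psi)\,D.
$$
In particular, $|E_hU|\le D$. Now take $\psi(s)=\min(s^2,\tau^2)$ with $\tau=m^2\rho^{d/2}$. The right-hand side is then $2\tau D\le C\rho^d$. Further, $0\le U^2-\psi(U)\le U^4/\tau^2$. By (4.5) and (4.6), the last variable has expectation at most $C\rho^d$ under both $P$ and $P_h$. This proves (4.4). □

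We continue with the proof of (i). Let $M^*=\sup_{0<\delta\le1}\delta M(\delta)$, which is finite and at least $2$. We have $V_0(u)\le r^dK(R)$ for $u\in\mathcal T_r$ and $r\le R$. Thus Lemma 4.1 gives
$$
M(2\delta)\le2+K(R)+C\log(M^*/\delta^2),\qquad0<\delta\le1/2.
$$
Multiply by $2\delta$ and take the supremum. Since $\delta\log(1/\delta)$ is bounded, we get $M^*\le K(R)+C+C\log M^*$, and hence $M^*\le C(1+K(R))$. Lemma 4.1 with $\delta=1/4$ now yields
$$
|V_h(u)-V_0(u)|\le CR^d\log(2+K(R)),\qquad u\in\mathcal T_R,\ [h]_R\le a/2.
$$
Taking $h=\lambda u$ and integrating twice in $\lambda$ proves (2.3).

(ii) A bar will denote centering. Choosing $\lambda=\pm c/s_R$ in (2.3) gives $E\exp\{c|\bar X(u)|/s_R\}\le C$ for $u\in\mathcal T_R$.

Let $g$ be Lipschitz and depend on the sites in $\Lambda_\ell$, and put $Z=\sum_xu_xg_x$. There is a cube $B$ of side $R+2\ell$ such that, with $L=CX(1_B)$, both $L+Z$ and $L-Z$ are increasing in $\xi$. By association, for every real $\lambda$,
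$$
Ee^{2\lambda\bar L}\ge Ee^{\lambda(\bar L+\bar Z)}\,Ee^{\lambda(\bar L-\bar Z)}.
$$
Each factor on the right is at least one, so each is bounded by the left-hand side. Therefore
$$
\Big\|\sum_xu_x\bar g_x\Big\|_q\le C(g,q)\,s_R,\qquad u\in\mathcal T_R,\ q<\infty.\tag{4.7}
$$
This gives the moment bounds for $Y_R$.

Choose one $\ell$ for all the $g_j$, and put $\gamma(z)=\sum_{|y|\le2\ell}\operatorname{Cov}(X_0,X_{z+y})$. By (A.2), the covariance of $g_1$ with the translate of $g_2$ by $z$ has modulus at most $C\gamma(z)$. By slow variation, for every $\varepsilon\in(0,1)$,
$$
\sum_{|z|\le R}\gamma(z)\le CK(R),\qquad\sum_{\varepsilon R<|z|\le R/\varepsilon}\gamma(z)=o(K(R)).\tag{4.8}
$$
Moreover, $R^{-d}\sum_xf_1(x/R)f_2((x+z)/R)\to\int f_1f_2$ as $R\to\infty$ and $|z|/R\to0$. Together these facts give (2.5).

For (2.4) we use Newman's block argument [18]. Fix $\varepsilon\in(0,1)$ and partition $\mathbb Z^d$ into cubes $Q$ of side $\rho=\lceil\varepsilon R\rceil$. Write $Y_R=\sum_QY_Q$, where $Y_Q$ collects the terms with $x\in Q$. At most $C\varepsilon^{-d}$ of these are nonzero. Apply (A.2) to real and imaginary parts, splitting off one cube at a time. With (4.2) this gives
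$$
\Big|Ee^{iY_R}-\prod_QEe^{iY_Q}\Big|+\Big|\operatorname{Var}Y_R-\sum_Q\operatorname{Var}Y_Q\Big|\le\frac C{K(R)}\sum_{|z|\le CR}\gamma(z)\min(1,|z|/\rho).
$$
The right-hand side tends to zero by (4.8). By (4.7), $E|Y_Q|^3\le C\varepsilon^{3d/2}$ for large $R$. Taylor's formula then shows that $\prod_QEe^{iY_Q}$ differs from $\exp\{-\frac12\sum_Q\operatorname{Var}Y_Q\}$ by at most $C\varepsilon^{d/2}$. Let $R\to\infty$ and then $\varepsilon\to0$. □

4.2. *Proof of Corollary 2.1.* We verify (S) by a continuity argument of a type familiar in constructive field theory (cf. [6, 13]). The norm $\|\cdot\|_*$ plays the role of the Kato norm in potential theory.

LEMMA 4.2. *Let $\Lambda$ be finite. Let $G_t(x,y)\ge0$, $x,y\in\Lambda$, be continuously differentiable in $t\in[0,1]$, with $G_0(x,y)\le A_0w(x-y)$ and*
$$
\Big|\frac d{dt}G_t(x,y)\Big|\le A_1\sum_z|h_z|\sum_{z',z''\in\Lambda\cap(z+\Lambda_1)}G_t(x,z')G_t(z'',y).\tag{4.9}
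$$
*There is $a_0=a_0(d,A_0,A_1)>0$ such that $G_t(x,y)\le2A_0w(x-y)$ whenever $\|h\|_*\le a_0$.*

PROOF. One of $|x-z|$ and $|z-y|$ is at least $|x-y|/2$. Hence
$$
\sum_zw(x-z)|h_z|w(z-y)\le2^{1+d/2}\|h\|_*\,w(x-y).\tag{4.10}
$$
So $\alpha(t)=\max_{x,y}G_t(x,y)/w(x-y)$ satisfies $\alpha(t)\le A_0+C\|h\|_*\int_0^t\alpha^2$. If $4CA_0\|h\|_*<1$, this continuous function cannot reach $2A_0$. □

Consider the $\varphi^4$ model in a finite volume. The tilt $th$ only changes the coefficients of the $\varphi_z^2$, so (A.3) remains valid. The tilted two-point function satisfies
$$
\frac d{dt}G_t(x,y)=\sum_zh_z\operatorname{Cov}_{th}(\varphi_x\varphi_y,\varphi_z^2),
$$
and (4.9) follows from (A.3). By Griffiths' inequality, $G_0$ is dominated by its infinite volume limit. For $\|h\|_*\le a_0$, Lemma 4.2 thus gives
$$
\operatorname{Cov}_h(\varphi_x^2,\varphi_y^2)\le2G_1(x,y)^2\le Cw(x-y)^2.
$$

The density of $(|\varphi_x|)$ is a product of single-site factors and of the Ising partition function with couplings $\beta|\varphi_x||\varphi_y|$. By Griffiths' inequalities, its logarithm has nonnegative mixed second derivatives. The FKG theorem shows that $(\varphi_x^2)$ is associated.

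Finally, $\log Ee^{X(h)}=\int_0^1\sum_zh_zG_t(z,z)\,dt$ is bounded uniformly in the volume. For $\|h\|_*\le a_0/2$, the tilted measures therefore converge, with all moments, as the volume grows. Association and (2.1) pass to the limit. □

4.3. *Proof of Theorem 3.1.* We use the Edwards–Sokal coupling $(\sigma,\omega)$ of the Appendix. Let $\xi_{x,i}=\omega_{\{x,x+e_i\}}$ and $p=1-e^{-2\beta}$. For a bond $b=\{x,y\}$, write $\sigma_b=\sigma_x\sigma_y$.

We first verify (S). In finite volume, the tilt $th$ multiplies the weight $e^{2\beta}-1$ of the bond $\{z,z+e_i\}$ by $e^{th_z}$. The tilted measure is thus the coupling of another ferromagnet, in which this bond has strength
$$
\beta_z(t)=\tfrac12\log\big(1+(e^{2\beta}-1)e^{th_z}\big),\qquad|\beta_z'(t)|\le|h_z|/2.
$$
In particular, $\xi$ is associated under $P_h$, also in the infinite volume limit.

In case (a), differentiation in $t$ and (A.3) give (4.9) for the tilted two-point function. For small $\|h\|_*$, Lemma 4.2, (A.3) and (A.4) yield (2.1), uniformly in the volume.

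In case (b), put $q_b=p(e^{h_z}-1)$ for $b=\{z,z+e_i\}$. Conditioning on $\sigma$ gives
$$
Ee^{X(h)}=Z(q):=\Big\langle\prod_b\big(1+q_b(1+\sigma_b)/2\big)\Big\rangle .
$$
By (A.8) and the Pfaffian minor expansion, $Z(q)^2=\det(I+\sum_bq_bD_b\mathcal K)$. Here $D_b$ has the block $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ at $(b,b)$ and vanishes elsewhere. Let $\mathcal K^q=\sum_{n\ge0}\mathcal K(-\sum_bq_bD_b\mathcal K)^n$. For small $\|h\|_*$, (4.10) shows that this series converges and that its blocks are $O((1+\operatorname{dist}(b,b'))^{-1})$. For $b\ne b'$,
$$
\operatorname{Cov}_h(\omega_b,\omega_{b'})=(p+q_b)(p+q_{b'})\frac{\partial^2\log Z}{\partial q_b\partial q_{b'}}
=-\tfrac12(p+q_b)(p+q_{b'})\operatorname{tr}(D_b\mathcal K^qD_{b'}\mathcal K^q).
$$
This gives (2.1) again.

(i) By (A.4),
$$
\sum_{|x|\le R}\operatorname{Cov}(X_0,X_x)=\tfrac14p^2K(R)+C',
$$
with a constant $C'\ge0$. So $K$ is slowly varying, and the normings of Sections 2 and 3 have a ratio converging in $(0,\infty)$. We use that of Section 3 from now on.

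Every finite set $A$ of even cardinality is the set of odd-degree vertices of some finite set $\Gamma$ of nearest-neighbour bonds. Then
$$
\sigma_A=\prod_{b\in\Gamma}\sigma_b=E\Big[\prod_{b\in\Gamma}(2\omega_b/p-1)\,\Big|\,\sigma\Big].
$$
Hence every even local $F$ equals $E[g\mid\sigma]$ for a local function $g$ of $\xi$. As $\xi$ is $\{0,1\}$-valued, $g$ may be taken Lipschitz. Jensen's inequality transfers (4.7) from $g$ to $F$. By conditional independence, covariances of distant translates are the same for the functions $F$ as for the functions $g$. So the proof of (2.5) applies unchanged.

Let $Y_R=\sum_jW_R^{F_j}(f_j)$, and let $Y_R'=\sum_jW_R^{g_j}(f_j)$ be the corresponding function of $\xi$. Given $\sigma$, the difference $Y'_R-Y_R$ is a sum of $O(R^d)$ centered terms of size $O(1/s_R)$, with a fixed range of dependence. Its conditional variance $v_R(\sigma)$ is bounded, and each higher conditional cumulant tends to zero uniformly in $\sigma$. Therefore
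$$
E[e^{i(Y'_R-Y_R)}\mid\sigma]=e^{-v_R(\sigma)/2}+o(1)
$$
uniformly in $\sigma$.

Now $s_R^2v_R$ is a combination, with bounded coefficients, of translates of finitely many even local functions over a cube of side $O(R)$. By (4.7), $\operatorname{Var}v_R\le Cs_R^{-2}\to0$. Thus, for any spin functions $H_R$ with $|H_R|\le1$,
$$
E[H_Re^{iY_R'}]=e^{-\langle v_R\rangle/2}\langle H_Re^{iY_R}\rangle+o(1).\tag{4.11}
$$
We also have $\operatorname{Var}Y_R'=\operatorname{Var}Y_R+\langle v_R\rangle$. Taking $H_R=1$ transfers (2.4) from $Y'_R$ to $Y_R$.

(ii) By Griffiths' inequality it suffices to treat $F=\sigma_A$, with $A$ nonempty and even. We work in a large finite volume. Let $I_A=E[\sigma_A\mid\omega]$, the indicator of the increasing event that every cluster meets $A$ in an even number of sites. Since $I_{A\triangle B}\ge I_AI_B$, we have $\operatorname{Cov}(\sigma_A,\sigma_B)\ge\operatorname{Cov}(I_A,I_B)$. Association given $\omega_b$ shows that, for increasing $H$ and $H'$,
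$$
\operatorname{Cov}(H,H')\ge\operatorname{Cov}\big(E[H\mid\omega_b],E[H'\mid\omega_b]\big)\ge\operatorname{Cov}(H,\omega_b)\operatorname{Cov}(\omega_b,H').\tag{4.12}
$$

Fix $i$. Take $y\in A$ with minimal $i$th coordinate, and let $b=\{y,y+e_i\}$. Consider the event that all other bonds at $y$ are closed and that fixed nearest-neighbour paths avoiding $y$, which join $y+e_i$ to all of $A\setminus\{y\}$, are open. Its probability is bounded below uniformly in the volume, and on it $I_A=\omega_b$.

Condition on all bonds other than $b$. The conditional means of $I_A$ and $\omega_b$ are increasing, so their covariance is nonnegative. The expected conditional covariance is bounded below by the preceding observation. Hence $\operatorname{Cov}(I_A,\omega_b)\ge c>0$. Using (4.12) twice and then (A.4), we get
$$
\operatorname{Cov}(\sigma_A,\sigma_{A+x})\ge c\operatorname{Cov}(\sigma_b,\sigma_{b+x}).
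$$
This passes to infinite volume and holds for each direction $i$. Since $\mathcal E_0$ is a sum of $d$ bond variables, the assertion follows from (2.5) and the Cauchy–Schwarz inequality. □

4.4. *Proofs of Theorem 3.2 and Corollary 3.1.* Put $\chi_R=\sum_{|x|\le R}G(x)$. For fixed $n$,
$$
\Sigma_{nR}\le C_n\Sigma_R,\qquad R^4\chi_{nR}\le C_n\Sigma_R,\qquad\Sigma_R\le CR^6,\qquad\Sigma_R/R^4\to\infty.\tag{4.13}
$$
The first bound follows from $G\ge0$ and Minkowski's inequality, after covering $\Lambda_{nR}$ by translates of $\Lambda_R$. The second then follows from $r^4\chi_r\le\Sigma_{2r}$. The third follows from (1.2), and the last holds because $\sum_xG(x)=\infty$ at $\beta_c$ (Simon [22]).

(i) For $A$ of odd cardinality, choose a finite bond set $\Gamma$ whose odd-degree vertices form $A\triangle\{0\}$. For a current $\mathbf n$, put
$$
U_A(\mathbf n)=\prod_{b\in\Gamma}(\tanh\beta)^{(-1)^{\mathbf n_b}},\qquad U_{\{0\}}=1.
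$$
In the high temperature expansion, take the symmetric difference of each bond set with the chosen sets $\Gamma$. For odd $A,B$ and large $|x|$, this gives
$$
\langle\sigma_A\sigma_{B+x}\rangle=G(x)\,\mathbf E^{0x}\big[U_A\,(U_B)_x\big].
$$
The functions $U_A$ are local and take finitely many positive values. By (A.7), the limit $c(\sigma_A)=\lim_{|x|\to\infty}\mathbf E^{0x}U_A$ exists and is positive. By (A.7) and translation invariance, the expectation in the last display tends to $c(\sigma_A)c(\sigma_B)$.

Extend $c$ linearly and put $H=F-c(F)\sigma_0$. Then $\langle HH_x\rangle=o(G(x))$. For every $\varepsilon>0$, (4.13) gives $\langle T^H_R(f)^2\rangle\le C\varepsilon+C_\varepsilon R^4/\Sigma_R$, which proves (i).

For (ii) we need a three-point estimate.

LEMMA 4.3. *For fixed $n$,*
$$
\Theta_R:=\sum_{x,y,z\in\Lambda_{nR}}\operatorname{Cov}(\mathcal E_x,\sigma_y\sigma_z)=o(s_R\Sigma_R).
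$$

PROOF. By (A.3) and (4.13),
$$
\Theta_R\le CR^4\chi_{3nR}^2\le CR^{-4}\Sigma_R^2\le CR^2\Sigma_R.\tag{4.14}
$$
This suffices if $K$ is unbounded. Suppose from now on that $K$ is bounded. It is enough to prove $\Theta_R=o(R^8)$, for then (4.14) gives $\Theta_R^2=o(R^4\Sigma_R^2)$.

Let $\nu_R$ be the positive measure with mass $R^{-8}\operatorname{Cov}(\mathcal E_x,\sigma_y\sigma_z)$ at $(x,y,z)/R$. By (A.3) and (1.2), these measures are locally bounded, and every vague limit has a density at most $C|x-y|^{-2}|x-z|^{-2}$. Let $\mathcal R$ be the set of vectors $\pm e_i$ and $\pm e_i\pm e_j$, $i\ne j$. Almost every triple $(x,y,z)$ is such that neither $y-x$ nor $z-x$ is orthogonal to a vector of $\mathcal R$. It suffices to find, for each such triple, open cubes $B_1\ni x$, $B_2\ni y$ and $B_3\ni z$ with $\nu_R(B_1\times B_2\times B_3)\to0$.

Write $\sigma[B]$ and $\bar{\mathcal E}[B]$ for the sums of the spins and of the centered energies over the sites in $RB$. Then
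$$
\nu_R(B_1\times B_2\times B_3)=R^{-8}\big\langle\bar{\mathcal E}[B_1]\,\sigma[B_2]\,\sigma[B_3]\big\rangle .
$$
By (A.3), (4.13) and Theorem 3.1,
$$
\|\sigma[B]\|_4\le CR^3,\qquad\|\bar{\mathcal E}[B]\|_4\le CR^2.\tag{4.15}
$$

*First case: $(y-x)\cdot v>0$ and $(z-x)\cdot v>0$ for some $v\in\mathcal R$.* For small cubes, a hyperplane orthogonal to $v$ separates $B_1$ from $B_2\cup B_3$, at positive distance from both. Let $\theta$ be the reflection in a corresponding lattice hyperplane. As $K$ is bounded,
$$
\big\langle\bar{\mathcal E}[B_1]\,\theta\bar{\mathcal E}[B_1]\big\rangle\le CR^4\sum_{|x'|\ge cR}\operatorname{Cov}(\mathcal E_0,\mathcal E_{x'})=o(R^4).
$$
By (A.5) and (4.15), $\nu_R(B_1\times B_2\times B_3)\to0$. This argument applies to any three cubes separated in this way.

*Second case: $(y-x)\cdot v$ and $(z-x)\cdot v$ have opposite signs for every $v\in\mathcal R$.* Choose orthogonal signed coordinate vectors $e,e'$ with $0<(z-x)\cdot e<(z-x)\cdot e'$. Then
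$$
y\cdot e<x\cdot e<z\cdot e,\qquad(y-x)\cdot(e-e')>0.
$$
Take the cubes so small that these inequalities hold, with a margin, for all their points. For small $\eta>0$, put $l=2\lfloor\eta R\rfloor$ and
$$
\alpha_R(j)=\nu_R\big(B_1\times B_2\times(B_3+(j-1)le/R)\big),\qquad j=0,1,2,\dots
$$
For all $j\ge0$, one lattice hyperplane orthogonal to $e$ separates the third factor from the first two. By (A.6) and (4.15),
$$
\alpha_R(j)=\int_{[0,1]}s^j\,\mu_R(ds),
$$
where the signed measures $\mu_R$ have bounded total variation.

There is $j_0$ such that, for each $j\ge j_0$, a hyperplane orthogonal to $e-e'$ separates $B_1$ from the other two cubes. By the first case, $\alpha_R(j)\to0$ for these $j$. By the Stone–Weierstrass theorem, the function $s$ is a uniform limit on $[0,1]$ of linear combinations of the $s^j$, $j\ge j_0$. Hence $\alpha_R(1)\to0$, as required. □

(ii) Write $T_R(f)=\sum_xm_x\sigma_x$, and let $Y'_R$ be as in Section 4.3. In finite volume, with $\mathcal C$ ranging over the clusters of $\omega$, put
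$$
\Pi=E[e^{iT_R(f)}\mid\omega]=\prod_{\mathcal C}\cos\Big(\sum_{x\in\mathcal C}m_x\Big),
$$
$$
\Psi=E\Big[\Big(\sum_x|m_x|\sigma_x\Big)^2\,\Big|\,\omega\Big]=\sum_{\mathcal C}\Big(\sum_{x\in\mathcal C}|m_x|\Big)^2.
$$
Since $|\cos(s+t)-\cos s\cos t|\le|st|$, merging two clusters changes $\Pi$ by no more than it increases $\Psi$. So $\Psi\pm\Pi$ are increasing. For suitable $C$ and $n$, the function $L=Cs_R^{-1}X(1_{\Lambda_{nR}})$ makes $L\pm\cos Y_R'$ and $L\pm\sin Y'_R$ increasing. By (A.1),
$$
\big|Ee^{iT_R(f)+iY'_R}-Ee^{iT_R(f)}\,Ee^{iY'_R}\big|\le2\operatorname{Cov}(\Psi,L).
$$
We have $\operatorname{Cov}(\Psi,\omega_b)=\frac p2\operatorname{Cov}((\sum_x|m_x|\sigma_x)^2,\sigma_b)$. In the infinite volume limit, the right-hand side above is therefore at most $C\Theta_R/(s_R\Sigma_R)$. This tends to zero by Lemma 4.3. Applying (4.11) with $H_R=e^{iT_R(f)}$ and with $H_R=1$ replaces $Y'_R$ by $Y_R$. Theorem 3.2 is proved.

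We turn to Corollary 3.1. By [2], Proposition 1.4, every limit point of $T_R(f)$ is Gaussian when $f$ is continuous. This extends to all test functions, because (4.13) gives $\langle T_R(f)^2\rangle\le CR^{-4}\sum_xf(x/R)^2$ for $f$ supported in a fixed cube. The first assertion now follows from Theorems 3.1(i) and 3.2 by the Cramér–Wold device.

For the second, take $f=1_{[-1,1]^4}$. If $|A|$ is even, use (2.4), (2.5) and Theorem 3.1(ii). If $|A|$ is odd, use Theorem 3.2(i), together with $c(\sigma_A)>0$ and $\langle T_R(f)^2\rangle=1$. □

## APPENDIX: CORRELATION INEQUALITIES AND REPRESENTATIONS

*Association* (Newman [18, 19]). Let $H,H',L,L'$ be square integrable functions of an associated family $(\xi_j)$, with $L\pm H$ and $L'\pm H'$ increasing. Expanding $\operatorname{Cov}(L+H,L'\mp H')+\operatorname{Cov}(L-H,L'\pm H')\ge0$ gives
$$
|\operatorname{Cov}(H,H')|\le\operatorname{Cov}(L,L').\tag{A.1}
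$$
In particular, if the local functions $H,H'$ have Lipschitz constants $l_j,l'_j$ in the coordinate $\xi_j$, then
$$
|\operatorname{Cov}(H,H')|\le\sum_{j,j'}l_jl'_{j'}\operatorname{Cov}(\xi_j,\xi_{j'}).\tag{A.2}
$$

*The inequalities of Griffiths and Lebowitz* [13, 17]. In a ferromagnet with pair interactions and no external field, products of spins have nonnegative means and covariances. For arbitrary, possibly coinciding, sites,
$$
0\le\operatorname{Cov}(\sigma_x\sigma_y,\sigma_{x'}\sigma_{y'})\le\langle\sigma_x\sigma_{x'}\rangle\langle\sigma_y\sigma_{y'}\rangle+\langle\sigma_x\sigma_{y'}\rangle\langle\sigma_y\sigma_{x'}\rangle.\tag{A.3}
$$
The same holds for $\varphi^4$ spins with site-dependent quadratic coefficients [23].

*The Edwards–Sokal coupling* (see Grimmett [14]). Let the bond $b$ have strength $J_b$, and put $p_b=1-e^{-2J_b}$. Given $\sigma$, let the $\omega_b$ be independent Bernoulli variables with means $p_b(1+\sigma_b)/2$. Then
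$$
\operatorname{Cov}(\omega_b,\omega_{b'})=\tfrac14p_bp_{b'}\operatorname{Cov}(\sigma_b,\sigma_{b'})+1_{\{b=b'\}}E\operatorname{Var}(\omega_b\mid\sigma).\tag{A.4}
$$
In finite volume, $\omega$ has weight $2^{\#\text{clusters}}\prod_b(e^{2J_b}-1)^{\omega_b}$, and given $\omega$ the clusters receive independent symmetric signs. This law satisfies the FKG lattice condition. It is therefore associated, also after conditioning on any set of bonds, and conditional means of increasing functions are increasing. Given all other bonds, $b$ is open with probability between $p_b/2$ and $p_b$.

*Reflection positivity* [11, 13]. Consider the nearest-neighbour model. Let $\theta$ be the reflection in $\{x:x\cdot v=j\}$, where $j\in\mathbb Z$ and $v$ is one of $\pm e_i$ or $\pm e_i\pm e_{i'}$, $i\ne i'$. Let $F$ and $H$ be local functions of the spins in $\{x\cdot v\le j\}$ and $\{x\cdot v\ge j\}$, respectively. Then
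$$
\langle FH\rangle^2\le\langle F\,\theta F\rangle\langle H^2\rangle.\tag{A.5}
$$
If $v=\pm e_i$, translation by $v$ acts as a self-adjoint contraction, the transfer matrix. Hence, for each even $l\ge2$, there is a signed measure $\mu$ of total variation at most $\|F\|_2\|H\|_2$ such that
$$
\langle FH_{nlv}\rangle=\int_{[0,1]}s^n\,\mu(ds),\qquad n=0,1,2,\dots\tag{A.6}
$$

*Mixing of random currents.* Let $\mathbf P^{0x}$ be the infinite volume law of the critical nearest-neighbour random current on $\mathbb Z^4$ with sources $0$ and $x$. In finite volume, its set $\Gamma$ of bonds with odd current has weight $(\tanh\beta)^{|\Gamma|}$ among the bond sets whose odd-degree vertices are $0$ and $x$. We use the mixing theorem of [2] in the form stated by Panis [21], Section 2.1. For all $\varepsilon>0$ and $n$, there is $N$ such that
$$
|\mathbf P^{0x}(\mathcal A\cap\mathcal B)-\mathbf P^{0x}(\mathcal A)\mathbf P^{0x}(\mathcal B)|\le\varepsilon,\qquad|\mathbf P^{0x}(\mathcal A)-\mathbf P^{0x'}(\mathcal A)|\le\varepsilon,\tag{A.7}
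$$
whenever $x,x'\notin\Lambda_N$, the event $\mathcal A$ depends on bonds in $\Lambda_n$, and $\mathcal B$ depends on bonds outside $\Lambda_N$.

*The planar model.* At criticality on $\mathbb Z^2$, Fisher's dimer representation provides an antisymmetric matrix $\mathcal K$, with $2\times2$ blocks indexed by pairs of bonds, such that for every finite bond set $\Gamma$,
$$
\Big\langle\prod_{b\in\Gamma}\frac{1+\sigma_b}2\Big\rangle=\operatorname{Pf}\big(\mathcal K(b,b')\big)_{b,b'\in\Gamma},\qquad\|\mathcal K(b,b')\|\le\frac C{1+\operatorname{dist}(b,b')}.\tag{A.8}
$$
See Boutillier and de Tilière [4]. This is used only in case (b) of Theorem 3.1.
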